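\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\title{Finite descent and integral points\\ over totally real and CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\Ga}{\Gamma}
\newcommand{\kbar}{{\bar k}}
\newcommand{\ov}{\overline}
\newcommand{\dO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\rH}{{\rm H}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\dem}{\paragraph{Proof:}}
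\newcommand{\rem}{\paragraph{Remark:}}
\newcommand{\rems}{\paragraph{Remarks:}}
\newcommand{\fin}{\hfill$\square$\vskip 3mm}

\begin{document}
\maketitle

\subsection*{Introduction}

Let $X$ be a hyperbolic curve, always smooth and geometrically connected,
over a number field $k$. We write $\Ga_k=\Gal(\kbar/k)$ and
$\ov X=X\times_k\kbar$. Each point $a\in X(k)$ splits the fundamental exact
sequence
\begin{equation}\label{fund}
1\to\pi_1(\ov X)\to\pi_1(X)\to\Ga_k\to 1
\end{equation}
by a section $s_a$. Sections will be considered up to conjugation by
$\pi_1(\ov X)$, and those of the form $s_a$ are called {\bf rational}. Let
$\bA_k^f$ be the ring of finite adeles. A section $s$ is {\bf adelic} if there
is a point $(P_v)\in X(\bA_k^f)$ such that, at each finite place $v$, the local
section induced by $s$ is $s_{P_v}$.\footnote{The term is from \cite{stixbir}.
We drop the conditions at the archimedean places, which makes our statements
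stronger.} For affine $X$ this requires $P_v$ to be integral for almost all
$v$.

Harari and Stix showed in \cite{hs}, Theorem~2.1, that the points $(P_v)$
arising in this way are exactly those which survive every torsor under a finite
$k$-group scheme. Call their set $X(\bA_k^f)^{\text{f-cov}}$. Grothendieck's
section conjecture therefore predicts the following property.
\begin{enumerate}
\item[(D)] Every adelic section of (\ref{fund}) is rational. In particular
$X(\bA_k^f)^{\text{f-cov}}=X(k)$.
\end{enumerate}
Property (D) implies that finite descent cuts out exactly the $S$-integral
points, for every finite set of places $S$ and every integral model. It thus
contains the $S$-Selmer section conjecture of Betts, Kumpitsch and L\"udtke,
\cite{bkl}, Conjecture~1.6. The purpose of this note is to prove it for the
thrice-punctured line $U=\bP^1-\{0,1,\infty\}$ over a large class of fields,
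see Theorems~\ref{real} and~\ref{cm}.

\paragraph{Main Theorem.} {\it Property {\rm (D)} holds for
$\bP^1-\{0,1,\infty\}$ over every totally real number field and over every CM
field.}

\medskip

We deduce (D) for the modular curves $Y_1(N)$ with $N\ge4$ over these fields,
for every once-punctured elliptic curve over $\bQ$ with full rational
$2$-torsion, and for the affine Mordell curves $y^2=x^3-m$ over $\bQ$ with
$m>0$. See Corollary~\ref{examples} for a longer list. No assumption is made on
Mordell--Weil ranks or on Tate--Shafarevich groups.

\medskip

The known general criteria for (D) use a nonconstant map to a commutative group
with finitely many integral points. Stoll \cite{stoll}, Theorem~8.6, uses an
abelian variety of rank $0$ with finite Tate--Shafarevich group. Stix
\cite{stixbir} uses $\bG_m$ over $\bQ$ or an imaginary quadratic field, and the
norm one torus of a CM field. This gives (D) for $U$ when $\dO_k^*$ is finite,
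and we know of no other field treated in the literature. The case of
$\bZ[1/2]$-points is reproved in \cite{bkl} by the Chabauty--Kim method.

The idea of applying modularity theorems to the Galois representations of a
section is due to Helm and Voloch \cite{helmvoloch}, who obtained the existence
of integral points on modular curves over $\bQ$. It was taken up by Baldi and
Grossi \cite{bg} for Hilbert modular varieties, under conjectural hypotheses,
and recently by Steklov \cite{steklov} over $\bQ$.

\medskip

Kummer theory attaches to an adelic section of $U$ an element of
$\dO_{k,S}^*\otimes\hat\bZ$. Its valuations are integers, but the exponents of
the fundamental units are a priori only profinite integers. Modularity by itself
does not remove this difficulty, because at a place of good reduction a Galois
representation does not determine the point $P_v$.

We therefore use a different family of abelian varieties for each place $v$.
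If $v$ lies above $p$, the family is made from the Chebyshev polynomial of
degree $p^m$, and it is wildly ramified at $v$. Its local Galois representation
is then irreducible. We show that such a representation, together with its
companions at the other primes, determines the abelian variety over the
$p$-adic field up to isogeny. Potential modularity now forces $P_v$ to be
\emph{algebraic}. Letting $m$ grow puts suitable coordinates of $P_v$ in a
multiplicative group of finite rank that is independent of $v$. Theorems of
Liardet and Stoll finish the proof.

We do not prove the full section conjecture. The method says nothing about
projective curves, about sections that are non-integral at infinitely many
places, or about general number fields.

\subsection*{Reminder on adelic sections}

Let $s$ be an adelic section of $X/k$. Its points $P_v$ are unique, see
\cite{stixbook}, Proposition~73. A {\bf neighbourhood} of $s$ is a connected
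finite \'etale cover $X'\to X$ together with a lift of $s$ to $\pi_1(X')$. It is
geometrically connected, and the lift is adelic, with points above the $P_v$.
Adelic sections are also preserved by finite extensions of $k$ and by morphisms
of curves.

A unit $f\in\dO(X)^*$ has a Kummer class in $\rH^1(\pi_1(X),\hat\bZ(1))$. Its
pullback by $s$ is an element
\[
\kappa_s(f)\in\widehat{k^*}:=\varprojlim_n k^*/(k^*)^n .
\]
The image of $\kappa_s(f)$ in $\widehat{k_v^*}\supset k_v^*$ is $f(P_v)$.

We will use two local--global theorems.
\begin{enumerate}
\item[(S)] (Stoll \cite{stoll}, Theorem~8.2.) Let $Z$ be a finite subscheme of
a smooth projective curve of genus at least $1$ over $k$. An adelic point that
survives all torsors under finite group schemes, and lies in $Z(k_v)$ for a set
of places $v$ of density $1$, comes from a point of $Z(k)$.
\item[(P)] (Porowski \cite{porowski}, Theorem~1.1.) Two sections of
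(\ref{fund}) whose localizations are conjugate at a set of places of density
$1$ are conjugate.
\end{enumerate}


\section{Results over arbitrary number fields}

The three lemmas in this section are known in substance, see \cite{stixbook}
and \cite{stixbir}. We prove them in the form in which they are needed.

\begin{lem}\label{central}
Let $X$ be a hyperbolic curve over a number field or a $p$-adic field $K$, and
let $s$ be a section. The centralizer of $s(\Ga_K)$ in $\pi_1(\ov X)$ is
trivial. Two splittings $\Ga_K\to\pi_1(X)$ that agree on an open subgroup are
equal.
\end{lem}

\dem Let $\gamma$ lie in the centralizer and let $N$ be an open characteristic
subgroup of $\pi_1(\ov X)$. The group $\Delta=\langle\gamma\rangle N$ is
normalized by $s(\Ga_K)$, so it is the geometric fundamental group of a
neighbourhood $X'$. Then $\Delta^{\rm ab}$ is the Tate module of the semiabelian
Albanese variety of $X'$. This variety has finitely many $K$-rational torsion
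points, so $\Delta^{\rm ab}$ has no nonzero $\Ga_K$-invariants. Hence
$\gamma\in[\Delta,\Delta]\subset N$. As $N$ is arbitrary, $\gamma=1$.

If $s$ and $s'$ agree on an open normal subgroup $H$, then $s'(g)^{-1}s(g)$
centralizes $s(H)$ for every $g\in\Ga_K$. We apply the first assertion over the
fixed field of $H$.
\fin

\begin{lem}\label{support}
Let $s$ be an adelic section of a hyperbolic curve $X/k$. Suppose that there is
a finite subscheme $Z\subset X$ with $P_v\in Z(k_v)$ for almost all $v$. Then
$s$ is rational.
\end{lem}

\dem Let $K=k(\sqrt{-1})$. The neighbourhoods $X'$ of $s|_{\Ga_K}$ of genus at
least $1$ are cofinal. For such an $X'$, the points $P'_w$ of the lifted section
survive all finite torsors over the completion of $X'$, by \cite{hs},
Theorem~2.1. The archimedean places of $K$ impose no condition. Almost all
$P'_w$ lie above $Z$. By (S) they are all equal to a single point
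$a'\in X'(K)$.

The points $a'$ are compatible as $X'$ varies. So $s|_{\Ga_K}=s_a$ for their
common image $a\in X(K)$. Moreover $a=P_v\in X(k_v)$ for each place $w\mid v$ of
$K$, so $a\in X(k)$ by Chebotarev's theorem. Lemma~\ref{central} gives $s=s_a$.
\fin

From now on, sets of places $S$ are finite and contain the archimedean places.

\begin{lem}\label{kummer}
Let $s$ be an adelic section of $X/k$ with point $P=(P_v)$, and let
$f\in\dO(X)^*$.
\begin{enumerate}
\item[(a)] If $f(P_v)\in\dO_v^*$ for all $v\notin S$, then
$\kappa_s(f)\in\dO_{k,S}^*\otimes\hat\bZ$.
\item[(b)] If $k$ is a CM field, with complex conjugation denoted by a bar,
then the finite idele $f(P)/\ov{f(P)}$ lies in $k^*$.
\end{enumerate}
\end{lem}

\dem (a) The classes in $k^*/(k^*)^n$ whose valuations outside $S$ are divisible
by $n$ form an extension of the $n$-torsion of the $S$-class group by
$\dO_{k,S}^*/n$. The class group is finite, so it contributes nothing in the
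limit over $n$.

(b) Put $\kappa=\kappa_s(f)$ and let $h$ be the class number. There is
$a\in k^*$ such that $f(P_v)^h/a$ is a unit at every finite place. By (a) we have
$\kappa^h/a\in\dO_k^*\otimes\hat\bZ$. For $\epsilon\in\dO_k^*$ the quotient
$\epsilon/\bar\epsilon$ is a root of unity. So a positive power of
$\kappa/\bar\kappa$ lies in $k^*$. Since $k^*$ is the product of a finite group
and a free abelian group, $\widehat{k^*}/k^*$ is torsion free. Hence
$\kappa/\bar\kappa\in k^*$, and we conclude by localizing.
\fin


\section{Results on Chebyshev curves}\label{family}

Let $F$ be a totally real number field. By an {\bf $F$-abelian variety} over a
field of characteristic $0$ we mean an abelian variety $A$ of dimension
$[F:\bQ]$ with an embedding $F\to\End(A)\otimes\bQ$. For each prime $\lambda$ of
$F$, its rational Tate module $V_\lambda(A)$ has dimension $2$ over $F_\lambda$.

The family below was constructed by Tautz, Top and Verberkmoes \cite{ttv}. It is
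one of Darmon's Frey families \cite{darmon}. These sources deal with prime
degree, whereas we need prime powers, so we give the details.

Let $W=\Spec\bQ[u,1/(u^2-1)]$. Fix an odd integer $n\ge5$ and a primitive $n$-th
root of unity $\zeta$, and put $F=\bQ(\zeta+\zeta^{-1})$. Let $T_n\in\bZ[t]$ be
the monic polynomial with $T_n(\xi+\xi^{-1})=\xi^n+\xi^{-n}$. In an algebraic
closure of $F(u)$ choose $z$ and $\xi_0$ with
\[
z+z^{-1}=2u,\qquad \xi_0^n=z .
\]
The roots of $T_n(t)-2u$ are $t_i=\zeta^i\xi_0+\zeta^{-i}\xi_0^{-1}$ for
$i\in\bZ/n$. We have
\[
t_i-t_j=(\zeta^i-\zeta^j)\,\xi_0^{-1}(\xi_0^2-\zeta^{-i-j}),
\qquad (z^2-1)^2=4z^2(u^2-1),
\]
and $\xi_0^2-\zeta^{-i-j}$ divides $z^2-1$. So the discriminant of $T_n(t)-2u$ is
invertible in $\bZ[1/2n,u,1/(u^2-1)]$.

An automorphism over $F(u)$ sends $\zeta$ to $\zeta^e$ and $\xi_0$ to
$\zeta^c\xi_0^{e'}$, with $e,e'=\pm1$. It then sends $t_i$ to $t_{e'(ei+c)}$. The
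action on the roots is therefore a homomorphism
\[
\delta:\pi_1(W_F)\to\bD_n=\{\,i\mapsto\pm i+c\,\}
\]
to the dihedral group of order $2n$. It has the following properties.
\begin{enumerate}
\item[($\delta$1)] Modulo translations, $\delta$ is the quadratic Kummer
character of $(\zeta-\zeta^{-1})^2(u^2-1)$.
\item[($\delta$2)] On the subgroup fixing $\zeta$ and $z$, the map $\delta$ is
translation by the Kummer character of $z$ modulo $n$.
\end{enumerate}
For a primitive $n$-th root of unity $\omega\in\ov\bF_2$, let
$\varrho_\omega:\bD_n\to\GL_2(\ov\bF_2)$ be induced from the character
$c\mapsto\omega^c$ of the translations. Since $n$ is odd, a nontrivial
translation has two distinct eigenlines, and every reflection swaps them. Thus
$\varrho_\omega$ is irreducible on each nonabelian subgroup of $\bD_n$.

\begin{prop}\label{cheb}
There is an abelian scheme $\cA\to W_F$ of relative dimension $[F:\bQ]$, with an
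action of $\dO_F$, that has the following properties.
\begin{enumerate}
\item[(i)] The monodromy representations
$R_\lambda:\pi_1(W_F)\to\GL_2(\dO_{F,\lambda})$ have cyclotomic determinant.
\item[(ii)] For $\lambda\mid2$, the reduction of $R_\lambda$ is isomorphic over
$\ov\bF_2$ to $\varrho_\omega\circ\delta$ for some $\omega$.
\item[(iii)] Let $L\supset F$ be a $p$-adic field with $p\nmid 2n$. If
$b\in\dO_L$ and $b^2-1\in\dO_L^*$, then the fibre $\cA_b$ has good reduction.
\item[(iv)] Let $\Omega\supset\ov\bQ$ be algebraically closed and let
$b\in W(\Omega)$. If $\cA_b$ is isogenous to an abelian variety defined over
$\ov\bQ$, then $b\in\ov\bQ$.
\end{enumerate}
\end{prop}

\dem Consider the smooth projective curves over $W$ with equations
\[
C:\ y^2=T_n(t)-2u,\qquad \tilde C:\ y^2=\xi^n+\xi^{-n}-2u .
\]
Let $\pi:\tilde C\to C$ be the double cover $t=\xi+\xi^{-1}$, and let $\sigma$ be
the automorphism $\xi\mapsto\zeta\xi$ of $\tilde C$. On the Jacobian $J$ of $C$
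put $\theta=\pi_*\sigma_*\pi^*$. The involution $\xi\mapsto\xi^{-1}$ conjugates
$\sigma$ to $\sigma^{-1}$, so also $\theta=\pi_*\sigma^{-1}_*\pi^*$. Hence
$\theta$ is defined over $W_F$ and is fixed by the Rosati involution.

The forms $(\xi^j-\xi^{-j})\,d\xi/(\xi y)$ with $1\le j\le(n-1)/2$ are a basis of
the regular differentials on $C$. They are eigenvectors of $\theta$, with
eigenvalues $\zeta^j+\zeta^{-j}$. So $\theta$ is killed by
\[
\Psi(t)=\prod_{j=1}^{(n-1)/2}(t-\zeta^j-\zeta^{-j})\in\bZ[t].
\]
Write $\Psi=\psi\Phi$, where $\psi$ is the minimal polynomial of
$\zeta+\zeta^{-1}$, and let $\cA\subset J$ be the image of $\Phi(\theta)$. It has
relative dimension $\deg\psi=[F:\bQ]$ and an action of $\bZ[t]/(\psi)=\dO_F$.

The Weil pairing gives (i), because $\theta$ is symmetric. The computation of the
discriminant gives (iii).

(ii) The group $J[2]$ is generated by the classes $e_i=(t_i,0)-\infty$, with the
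single relation $\sum e_i=0$. By construction $\theta e_i=e_{i+1}+e_{i-1}$. Choose
$\omega$ such that $\zeta+\zeta^{-1}$ reduces to $\omega+\omega^{-1}$ modulo
$\lambda$. The vectors $f_j=\sum_i\omega^{ij}e_i$ with $j\ne0$ form a basis of
$J[2]\otimes\ov\bF_2$, and $\theta f_j=(\omega^j+\omega^{-j})f_j$. Since $\Psi$ is
separable modulo $2$, the group $\cA[2]$ is the kernel of $\psi(\theta)$ on
$J[2]$. The reduction of $R_\lambda$ is thus the span of $f_1$ and $f_{-1}$, on
which $\bD_n$ acts by $\varrho_\omega$.

(iv) At $u=1$ the curve $C$ degenerates to the nodal rational curve
$y^2=(t-2)\Psi(t)^2$. So $J$, and hence $\cA$, has purely toric reduction there.
If $b$ were transcendental, the generic fibre of $\cA$ would become isogenous to a
constant abelian variety over a finite extension of $\ov\bQ(u)$. It would then
have potentially good reduction at $u=1$, a contradiction.
\fin


\section{Results over $p$-adic fields}

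In this section $L$ is a finite extension of $\bQ_p$. Abelian varieties over $L$
with isomorphic Tate modules need not be isogenous. Irreducibility removes this
defect.

\begin{prop}\label{rigid}
Let $F$ be totally real and let $A$ be an $F$-abelian variety over $L$. Suppose
that $V_{\lambda_0}(A)$ is an absolutely irreducible representation of $\Ga_L$
for some $\lambda_0\nmid p$.
\begin{enumerate}
\item[(a)] The representation $V_\lambda(A)$ is absolutely irreducible for every
$\lambda\nmid p$.
\item[(b)] Let $A'$ be an $F$-abelian variety over $L$ with
$V_\lambda(A')\cong V_\lambda(A)$ as $F_\lambda[\Ga_L]$-modules for all
$\lambda$, including those above $p$. Then $A$ and $A'$ are $F$-linearly
isogenous over a finite extension of $L$.
\end{enumerate}
\end{prop}

\dem For (a) we take $A'=A$ in what follows. Choose a finite Galois extension
$L'/L$, with group $G$, over which $A$ and $A'$ are semistable. The rational
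character group of the torus in the special fibre of $A$ is an $F$-vector space of
dimension $0$ or $1$. If the dimension were $1$, the Tate module of this torus
would give a $\Ga_L$-stable line in $V_{\lambda_0}(A)$. So $A$ extends to an
abelian scheme $\mathcal B$ over $\dO_{L'}$. Likewise $A'$ extends to
$\mathcal B'$. Let $B$ and $B'$ be the special fibres.

The group $G$ acts semilinearly on $\mathcal B$ and $\mathcal B'$, hence on $B$
and $B'$. It therefore acts on homomorphisms, and we put
\[
H=\big(\Hom(B,B')\otimes\bQ\big)^{F\text{-linear},\ G\text{-invariant}} .
\]
This is an $F$-vector space. We apply Tate's theorem over finite fields
\cite{tateend} and take the $F$-linear $G$-invariant part. This gives
\begin{equation}\label{tate}
H\otimes_FF_\lambda=\Hom_{F_\lambda[\Ga_L]}\big(V_\lambda(A),V_\lambda(A')\big)
\qquad\text{for }\lambda\nmid p .
\end{equation}
Taking $\lambda=\lambda_0$ shows that $H=Fh$ for some $h\neq0$.

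(a) Frobenius acts semisimply on $V_\lambda(B)$. So $V_\lambda(A)$ is semisimple
under $\Ga_{L'}$, and hence under $\Ga_L$. By (\ref{tate}) its endomorphisms are
the scalars.

(b) By Tate's theorem on $p$-divisible groups \cite{tatepdiv}, the isomorphisms
at the primes $\lambda\mid p$ come from a quasi-isogeny
\[
\varphi:\mathcal B[p^\infty]\to\mathcal B'[p^\infty]
\]
over $\dO_{L'}$, which is $F$-linear and $G$-invariant. Let $\bar\varphi$ be its
special fibre. By the $p$-part of Tate's theorem over finite fields \cite{wm}, we
have
\[
\Hom(B,B')\otimes\bZ_p=\Hom(B[p^\infty],B'[p^\infty]).
\]
So $\bar\varphi$ lies in $H\otimes\bQ_p$, that is, $\bar\varphi=ch$ with
$c\in F\otimes\bQ_p$. As $\bar\varphi$ is invertible, $c$ is a unit and $h$ is a
quasi-isogeny.

The algebra $F\otimes\bQ_p$ acts up to isogeny on $\mathcal B'[p^\infty]$ itself,
and not only on its special fibre. Thus $c^{-1}\varphi$ lifts the map induced by
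$h$ on $p$-divisible groups. By the Serre--Tate theorem, see \cite{katz},
Theorem~1.2.1, a nonzero integer multiple of $h$ lifts to the formal completions
of $\mathcal B$ and $\mathcal B'$. By Grothendieck's existence theorem it lifts to
a homomorphism $\mathcal B\to\mathcal B'$. This is an $F$-linear isogeny, because
its special fibre is one.
\fin

We need an elementary fact about a field $E$ of characteristic $0$.
\begin{enumerate}
\item[($\ast$)] If $E$ does not contain $\mu_p$ and $n=p^m$, then an element of
$E^*$ that is an $n$-th power in $E(\mu_n)$ is an $n$-th power in $E$.
\end{enumerate}
Indeed, the abelian group $\Gal(E(\mu_n)/E)$ contains an element $g$ such that
$g-1$ is invertible on $\mu_n$. So its cohomology with values in $\mu_n$
vanishes.

\begin{lem}\label{wild}
Let $p$ be odd and let $L/\bQ_p$ be unramified. Let $b\in\dO_L$ with
$b^2-1\in\dO_L^*$, and write $2b=z+z^{-1}$. Suppose that $z$ is not a root of
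unity. Take $n=p^m$ in Section~\ref{family}. Then for all large $m$ the group
$\delta(s_b(\Ga_{LF}))$ is nonabelian, and $V_\lambda(\cA_b)$ is an absolutely
irreducible representation of $\Ga_{LF}$ for $\lambda\mid2$.
\end{lem}

\dem The field $L'=L(z)=L(\sqrt{b^2-1})$ is unramified over $\bQ_p$. An element of
$L'^*$ that is a $p^m$-th power for every $m$ is a root of unity. So for large $m$
the element $z$ is not an $n$-th power in $L'$. By ($\ast$) it is not one in
$L'(\mu_n)$ either. By ($\delta$2) the image contains a nontrivial translation.

Since $\Gal(L'(\mu_n)/L')=(\bZ/n)^*$, some element of $\Ga_{LF}$ fixes $z$ and
inverts $\zeta$. By ($\delta$1) it acts as a reflection. So the image is
nonabelian, and Proposition~\ref{cheb}~(ii) gives the last assertion.
\fin

\rem For elliptic curves over $\bQ_p$, Proposition~\ref{rigid} may be compared
with Volkov's classification \cite{volkov}. For prime $n$, the inertial types of
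these Jacobians at $n$ have been studied in connection with Darmon's program, see
for instance \cite{bcdf}.


\section{Results over totally real fields}

Let $E$ be a totally real number field. By a newform we mean a cuspidal Hilbert
newform of parallel weight $2$ and trivial character. Its Galois representations
are normalized to have cyclotomic determinant, and they are called {\bf modular}.
We use the following known results.
\begin{enumerate}
\item[(M1)] (\cite{blggt}, Theorem~5.4.1, in rank $2$.) Consider a weakly
compatible system of $2$-dimensional representations of $\Ga_E$, in the sense of
\cite{blggt}, \S5.1. Suppose that it has cyclotomic determinant and Hodge--Tate
weights $\{0,1\}$ at every embedding, and that almost all its members are
absolutely irreducible. Then it becomes modular over a finite totally real Galois
extension of $E$.
\item[(M2)] (Solvable descent, \cite{blggt}, Lemma~2.2.2.) Let $E''/E'$ be a
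solvable Galois extension of totally real fields. Let $\rho$ be a $2$-dimensional
$\ell$-adic representation of $\Ga_{E'}$ with cyclotomic determinant. If
$\rho|_{\Ga_{E''}}$ is absolutely irreducible and modular, then $\rho$ is modular.
\item[(M3)] (\cite{carayol}, \cite{taylor}, and \cite{yzz}, \S3.2.) The
$\ell$-adic representations of a newform are compatible with the local Langlands
correspondence away from $\ell$. If the newform is supercuspidal at some finite
place, it transfers to a Shimura curve. Its representations are then the
$V_\lambda(B)$ for an $F_0$-abelian variety $B$ over $E$, where $F_0$ is the field
of Hecke eigenvalues.
\end{enumerate}

\begin{prop}\label{exist}
Let $E$ and $F$ be totally real. For each prime $\lambda$ of $F$ let
$\rho_\lambda:\Ga_E\to\GL_2(F_\lambda)$ be continuous with cyclotomic
determinant. Assume the following.
\begin{enumerate}
\item[(a)] For each finite place $w$ of $E$ there is an $F$-abelian variety $A_w$
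over $E_w$ with $V_\lambda(A_w)\cong\rho_\lambda|_{\Ga_{E_w}}$ for all $\lambda$.
Almost all $A_w$ have good reduction.
\item[(b)] There are $\lambda_0$ and a finite place $w_0$, of different residue
characteristics, such that $\rho_{\lambda_0}$ is absolutely irreducible on
$\Ga_{E_{w_0}}$ and on every open subgroup of $\Ga_E$.
\end{enumerate}
Then there are a number field $E'$ with $E\subset E'\subset E_{w_0}$ and an
$F$-abelian variety $A$ over $E'$ such that
$V_\lambda(A)\cong\rho_\lambda|_{\Ga_{E'}}$ for all $\lambda$.
\end{prop}

\dem The conditions defining a weakly compatible system are local, and the
semisimplifications of the $\rho_\lambda$ satisfy them by (a). Indeed, at a place
$w$ of good reduction the Frobenius polynomials lie in $F[t]$ and are independent
of $\lambda$ prime to $w$, see \cite{ribet}, Chapter~II. When $\lambda$ and $w$
have the same residue characteristic, $V_\lambda(A_w)$ is de Rham, and it is
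crystalline if the reduction is good. Its weights are $\{0,1\}$ at every
embedding, because the Lie algebra of $A_w$ is free of rank $1$ over
$F\otimes E_w$.

By Proposition~\ref{rigid}~(a), the representation $\rho_\lambda$ is absolutely
irreducible for every $\lambda$ prime to $w_0$. By (M1) the system becomes modular
over a totally real Galois extension $E''/E$. Let $E'=E''\cap E_{w_0}$ be the
decomposition field of a place above $w_0$. Then $E''/E'$ is solvable. By (b) and
(M2), the restriction of $\rho_{\lambda_0}$ to $\Ga_{E'}$ comes from a newform
over $E'$.

The field $E'$ has a place with completion $E_{w_0}$. At that place the newform is
supercuspidal, by (b) and (M3). Its Hecke field $F_0$ is generated by traces of
Frobenius, so it is a subfield of $F$. Let $B$ be as in (M3) and put
$A=B\otimes_{F_0}F$, defined up to isogeny. By Chebotarev's theorem,
$V_\lambda(A)$ and $\rho_\lambda|_{\Ga_{E'}}$ have the same semisimplification for
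every $\lambda$.

By Faltings \cite{faltings}, the $V_\lambda(A)$ are semisimple, and the dimension
of their endomorphism algebras is independent of $\lambda$. Since
$V_{\lambda_0}(A)$ is absolutely irreducible, they all are. Hence
$V_\lambda(A)\cong\rho_\lambda|_{\Ga_{E'}}$.
\fin

Now let $k$ be totally real, and let $s$ be an adelic section of $W_k$ with points
$u_v\in k_v$. Choose $d\in k^*$ representing $\kappa_s(u^2-1)$ modulo squares.
Then $s$ lifts to an adelic section $\tilde s$ of the \'etale double cover
\[
W_d:\quad d\eta^2=u^2-1,
\]
with points $(u_v,\eta_v)\in k_v^2$. Over $K=k(\sqrt d)$, the function
$f=u+\eta\sqrt d$ is a unit on $W_d$, and $f+f^{-1}=2u$. Let $S$ contain the places
above $2$ and above the primes ramified in $k$. We take $S$ so large that
$u_v\in\dO_v$ and $u_v^2-1\in\dO_v^*$ for $v\notin S$. For each $v$ we fix an
embedding $\kbar\subset\kbar_v$.

The next proposition is the main step.

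\begin{prop}\label{key}
Suppose that $d$ is not totally positive. Let $v\notin S$, and let $z\in\kbar_v$
satisfy $z+z^{-1}=2u_v$. Then $z\in\kbar$, and a positive power of $z$ lies in
$\dO_{K,S}^*$.
\end{prop}

\dem We may assume that $z$ is not a root of unity. Let $p$ be the residue
characteristic of $v$ and put $b=u_v$. Let $n=p^m\geq5$ be any power for which the
conclusion of Lemma~\ref{wild} holds with $L=k_v$. We use the notation of
Section~\ref{family} for this $n$. Put $E=kF$ and
\[
\rho_\lambda=R_\lambda\circ s|_{\Ga_E}:\Ga_E\to\GL_2(F_\lambda).
\]
At a finite place $w$ of $E$ above a place $v'$ of $k$, these are the Tate modules
of the fibre of $\cA$ at $u_{v'}\in E_w$. So condition (a) of
Proposition~\ref{exist} holds, by Proposition~\ref{cheb}~(iii). Let $w_0$ be the
place of $E$ given by $\kbar\subset\kbar_v$, and fix $\lambda_0\mid2$. By
Lemma~\ref{wild}, the representation $\rho:=\rho_{\lambda_0}$ is absolutely
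irreducible on $\Ga_{E_{w_0}}$.

\smallskip

{\it Step 1: $\rho$ is absolutely irreducible on every open subgroup of $\Ga_E$.}
Suppose not, and extend scalars to $\ov\bQ_2$. By Clifford theory, $\rho$ restricts
to a sum of two characters on some open normal subgroup. These are distinct,
because the Hodge--Tate weights are. So $\rho$ is induced from a character $\chi$ of
$\Ga_M$ for a quadratic extension $M/E$.

The reduction of $\rho$ is then reducible on $\Ga_M$, so $\delta(s(\Ga_M))$ is
abelian. On the other hand $\delta(s(\Ga_E))$ is a nonabelian subgroup of $\bD_n$.
As $n$ is odd, its only subgroup of index $2$ is its group of translations. By
($\delta$1) we find
\[
M=E\big(\sqrt{(\zeta-\zeta^{-1})^2\,d}\,\big).
\]
The element $(\zeta-\zeta^{-1})^2$ is totally negative, and $d$ is negative at some
real place. Hence $M$ has a real place.

The character $\chi$ is de Rham above $2$, so it comes from an algebraic Hecke
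character, see \cite{serre}, Chapter~III. Over a field with a real place, such a
character is a power of the norm times a character of finite order. The two
Hodge--Tate weights of $\rho$ are therefore equal, a contradiction.

\smallskip

{\it Step 2: $b$ is algebraic.} Proposition~\ref{exist} now gives an $F$-abelian
variety $A$ over a number field $E'\subset E_{w_0}$. Over $E_{w_0}$ we have
$V_\lambda(A)\cong V_\lambda(\cA_b)$ for all $\lambda$. By
Proposition~\ref{rigid}~(b), the varieties $A$ and $\cA_b$ are $F$-linearly
isogenous over $\kbar_v$. By Proposition~\ref{cheb}~(iv) we get $b\in\kbar$, and so
$z\in\kbar$.

\smallskip

{\it Step 3: comparison modulo $2$.} Both abelian varieties are now defined over
$\kbar$, and so is the isogeny. Thus the representations $\rho$ and
$V_{\lambda_0}(\cA_b)$ of $\Ga_{E(b)}$ are isomorphic on an open normal subgroup
$N$. By Step~1, the space of $N$-equivariant maps between them is a line, on which
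$\Ga_{E(b)}$ acts by a character $\epsilon$. It follows that
\[
\rho|_{\Ga_{E(b)}}\cong V_{\lambda_0}(\cA_b)\otimes\epsilon .
\]
Comparing determinants gives $\epsilon^2=1$. So $\epsilon$ is trivial modulo
$\lambda_0$, and the two representations have the same semisimplified reduction.

Put $K_1=K(z)$ and $\kappa=\kappa_{\tilde s}(f)\in\widehat{K^*}$. Neither depends on
$m$. Let
\[
\chi_\kappa,\ \chi_z:\ \Ga_{K_1(\mu_n)}\to\bZ/n
\]
be the Kummer characters of $\kappa$ and $z$. The field $K_1(\mu_n)$ contains
$E(b)$. By ($\delta$2) and Proposition~\ref{cheb}~(ii), the two reductions restrict
to $\omega^{\chi_\kappa}\oplus\omega^{-\chi_\kappa}$ and
$\omega^{\chi_z}\oplus\omega^{-\chi_z}$ over this field. Hence
$\chi_\kappa=\pm\chi_z$.

The equation $d\eta_v^2=b^2-1$ shows that $K_1\subset k_v(z)$, which is unramified
over $\bQ_p$. So $K_1$ does not contain $\mu_p$, and ($\ast$) gives
\begin{equation}\label{congr}
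\kappa= z^{\pm1}\quad\text{in } K_1^*/(K_1^*)^{p^m}.
\end{equation}

\smallskip

{\it Step 4: passage to the limit.} One of the two signs occurs in (\ref{congr}) for
infinitely many $m$. After replacing $z$ by $z^{-1}$ if necessary, $\kappa$ and $z$
have the same image in $\varprojlim_m K_1^*/(K_1^*)^{p^m}$.

Outside $S$, the local values of $f$ are roots of polynomials $t^2-2u_{v'}t+1$ with
integral coefficients, so they are units. By Lemma~\ref{kummer}~(a) we have
$\kappa\in\dO_{K,S}^*\otimes\hat\bZ$. Taking valuations shows that
$z\in\dO_{K_1,S}^*$. The map
\[
\dO_{K_1,S}^*\otimes\bZ_p\to\varprojlim_m K_1^*/(K_1^*)^{p^m}
\]
is injective. So $z$ has trivial image in $(\dO_{K_1,S}^*/\dO_{K,S}^*)\otimes\bZ_p$.
The group $\dO_{K_1,S}^*/\dO_{K,S}^*$ is finitely generated, so $z$ has finite order
in it.
\fin

\begin{theo}\label{real}
Let $k$ be totally real. Every adelic section of $U=\bP^1_k-\{0,1,\infty\}$ is
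rational.
\end{theo}

\dem Let $s$ be an adelic section with points $x_v\in k_v$. By Lemma~\ref{support}
it suffices to show that almost all $x_v$ lie in a fixed finite subset of $\kbar$.
The three functions
\[
u_\infty=2x-1,\qquad u_0=\frac2x-1,\qquad u_1=\frac2{1-x}-1
\]
are isomorphisms $U\to W_k$, and $u_c$ has its pole at the cusp $c$. Let
$d_c\in k^*$ represent $\kappa_s(u_c^2-1)$ modulo squares, and put
$K_c=k(\sqrt{d_c})$. We have the identity
\[
(u_\infty^2-1)(u_0^2-1)(u_1^2-1)
=4x(x-1)\cdot\frac{4(1-x)}{x^2}\cdot\frac{4x}{(1-x)^2}=-64 .
\]
So $d_0d_1d_\infty$ is totally negative.

\smallskip

Suppose first that some $d_c$ is totally negative. Here we can use the norm one torus
as in \cite{stixbir}. The field $K_c$ is CM. We identify $U$ with $W_k$ by $u_c$ and
use the notation introduced before Proposition~\ref{key}. Let $P$ be the adelic point
of $\tilde s$. The idele $f(P)=(u_v+\eta_v\sqrt{d_c})$ of $K_c$ satisfies
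$f(P)\ov{f(P)}=1$. By Lemma~\ref{kummer}~(b), its square is an element
$\alpha\in K_c^*$. Then $4u_v^2=\alpha+\alpha^{-1}+2$ for all $v$, which leaves
finitely many values for $x_v$.

\smallskip

Suppose now that no $d_c$ is totally negative. If two of them were totally positive,
the third would be totally negative. So there are two cusps $c\ne c'$ such that
neither $d_c$ nor $d_{c'}$ is totally positive. Take $S$ large enough for both $u_c$
and $u_{c'}$. Let $\Lambda\subset\kbar^*$ be the group of elements with a positive
power in $\dO_{K_c,S}^*\cdot\dO_{K_{c'},S}^*$. It has finite rank.

Consider the finite \'etale cover $Y\to\ov U$ given by
\[
z+z^{-1}=2u_c(x),\qquad z'+z'^{-1}=2u_{c'}(x).
\]
By Proposition~\ref{key}, each $x_v$ with $v\notin S$ is the image of a point of
$Y(\kbar)$ with $(z,z')\in\Lambda^2$. The map $(z,z')$ embeds $Y$ into $\bG_m^2$. On
the smooth completion of a component of $Y$, the functions $z$ and $z'$ are
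nonconstant. The divisor of $z$ lies above $c$, and that of $z'$ lies above $c'$. So
no monomial $z^iz'^j$ with $(i,j)\neq(0,0)$ is constant on a component.

Liardet's theorem \cite{liardet} states that an irreducible curve in $\bG_m^2$, in
characteristic $0$, which meets a subgroup of finite rank in an infinite set is a
translate of a subtorus. Hence $Y(\kbar)\cap\Lambda^2$ is finite, as required.
\fin

\rems (1) The integrality of the adelic point is used twice. It makes the
$\rho_\lambda$ unramified almost everywhere, and it makes the rank of $\Lambda$
finite.

\smallskip

(2) Harari and Voloch conjecture in \cite{hv} that the Brauer--Manin obstruction
already cuts out the $S$-integral points of $U$, and they relate this to Skolem's
conjecture on exponential equations. Our proof uses nonabelian covers, through the
$R_\lambda$, and it does not prove that conjecture.


\section{Results over CM fields}

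Over a CM field no analogue of the construction of $B$ in (M3) is known. We get
around this by showing that an adelic section is either rational for an elementary
reason, or descends to the maximal real subfield.

\begin{theo}\label{cm}
Let $k$ be a CM field. Every adelic section of $U=\bP^1_k-\{0,1,\infty\}$ is
rational.
\end{theo}

\dem Let $k^+$ be the maximal totally real subfield. Let $s$ be an adelic section
with point $x=(x_v)\in\bA_k^f$. We apply Lemma~\ref{kummer}~(b) to the two standard
units on $U$. It gives $\alpha,\beta\in k^*$ with
\[
x=\alpha\bar x,\qquad 1-x=\beta(1-\bar x).
\]
Hence $(\beta-\alpha)\bar x=\beta-1$. If $\alpha\ne\beta$, then $x\in k$ and
Lemma~\ref{support} applies. Otherwise $\alpha=\beta=1$. Then $x=\bar x$, that is,
$x\in U(\bA^f_{k^+})$.

In this case choose $\gamma\in\pi_1(U_{k^+})$ whose image $g\in\Ga_{k^+}$ is not in
$\Ga_k$. The formula
\[
s'(h)=\gamma\,s(g^{-1}hg)\,\gamma^{-1}
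\]
defines a section of $U_k$. By transport of structure it is adelic, with point
$\bar x=x$. By (P), the sections $s$ and $s'$ are conjugate. After multiplying
$\gamma$ by an element of $\pi_1(\ov U)$, we may therefore assume that $\gamma$
normalizes $s(\Ga_k)$.

So the normalizer of $s(\Ga_k)$ in $\pi_1(U_{k^+})$ maps onto $\Ga_{k^+}$. The kernel
of this map is the centralizer of $s(\Ga_k)$ in $\pi_1(\ov U)$, which is trivial by
Lemma~\ref{central}. Thus $s$ extends to a section $s^+$ of $U_{k^+}$.

At each finite place $v$ of $k^+$, the localization of $s^+$ agrees with a conjugate
of $s_{x_v}$ on an open subgroup. By Lemma~\ref{central} they are equal. So $s^+$ is
adelic. It is rational by Theorem~\ref{real}, and so is its restriction $s$.
\fin


\section{Applications to other curves}

A compositum of totally real or CM fields is again totally real or CM.

\begin{theo}\label{criterion}
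Let $s$ be an adelic section of a hyperbolic curve $X/k$. Suppose that there are a
totally real or CM field $K\supset k$, a neighbourhood $X'$ of $s|_{\Ga_K}$, and a
nonconstant morphism $\phi:X'\to U_K$. Then $s$ is rational.
\end{theo}

\dem By Theorems~\ref{real} and~\ref{cm}, the image under $\phi$ of the lifted
section is $s_a$ for some $a\in U(K)$. So all local points of the lift lie in the
finite scheme $\phi^{-1}(a)$. We apply Lemma~\ref{support} to the image of this
scheme in $X$.
\fin

\begin{cor}\label{examples}
Property {\rm (D)} holds for $X/k$ in each of the following cases.
\begin{enumerate}
\item[(a)] The field $k$ is totally real or CM, and $X$ has a nonconstant map to
$\bP^1_k$ that omits three points defined over a CM field. This covers all
sufficiently small open subsets of any curve over $k$. It also covers the Thue curves
$G(x,y)=m$, where $m\neq0$ and $G$ is a squarefree binary form with at least three
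linear factors over a CM field.
\item[(b)] The field $k$ is totally real or CM, and $X=Y_1(N)$ with $N\ge4$.
\item[(c)] We have $k=\bQ$, and $X$ is the affine curve $y^2=g(x)$, where $g$ is
separable with at least three rational roots.
\item[(d)] The field $k$ is totally real, and $X$ is the affine curve $y^2=x^n+D$,
where $n\ge3$ is odd and $D$ is totally negative.
\end{enumerate}
\end{cor}

\dem Let $s$ be an adelic section. In each case we verify the hypothesis of
Theorem~\ref{criterion}.

(a) Take $X'=X_K$ and move the three points to $0,1,\infty$. For a Thue curve the map
is $(x,y)\mapsto[x:y]$.

(b) For $N=4,5$ the curve is the complement in $\bP^1$ of at least three cusps, all
defined over $\bQ(\mu_N)$. For $N\ge6$, let $Q$ be the universal point of order $N$
and let $x$ be a Weierstrass coordinate. The values $x(Q)$, $x(2Q)$, $x(3Q)$ are
everywhere finite and distinct. So
\[
\phi=\frac{x(2Q)-x(Q)}{x(3Q)-x(Q)}
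\]
is a morphism to $U$, independent of the choice of $x$. It tends to $1$ at the cusp
given by the point $q^{1/N}$ on the Tate curve, so it is not constant.

(c) Let $e_1,e_2,e_3$ be rational roots of $g$. Each $x-e_i$ has even order at every
point of $X$. So adjoining square roots $r_i$ of the $x-e_i$ and normalizing defines a
$\mu_2^3$-torsor over $X$. Its pullback by $s$ is split by a multiquadratic field $K$,
which is totally real or CM. A component $X'$ of the torsor over $K$ is thus a
neighbourhood of $s|_{\Ga_K}$. The relations $(r_i-r_j)(r_i+r_j)=e_j-e_i$ show that
the $r_i-r_j$ with $i\ne j$ are units on $X'$. Hence $\phi=(r_1-r_2)/(r_1-r_3)$ maps
$X'$ to $U_K$. It is nonconstant, because $r_1,r_2,r_3$ are linearly independent over
$\ov\bQ(x)$.

(d) The field $K_0=k(\sqrt D)$ is CM. Over $K_0$ consider the $\mu_n$-torsor
\[
X':\ r^n-r'^n=2\sqrt D,\qquad x=rr',\quad y=r^n-\sqrt D ,
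\]
which extracts an $n$-th root of $y+\sqrt D$. Let $\gamma\in K_0^*/(K_0^*)^n$ be its
pullback by $s$. Since $(y+\sqrt D)(y-\sqrt D)=x^n$ and $s$ is defined over $k$, we
have $\gamma\bar\gamma=1$. As $n$ is odd, this gives
$\gamma=(\gamma/\bar\gamma)^{(n+1)/2}$.

So $\gamma$ has a representative all of whose complex conjugates lie on the unit
circle. The same holds for an $n$-th root $\vartheta$ of this representative, and
therefore $\bQ(\vartheta)$ is totally real or CM. Over the CM field
$K=K_0(\mu_n,\vartheta)$ the section lifts to $X'$. The nonconstant map $[r:r']$ on
$X'$ omits the $n\ge3$ points of $\mu_n$.
\fin

\begin{cor}\label{hasse}
Let $X/k$ be an affine curve as in Corollary~\ref{examples}, and let $\mathcal X$ be
an affine model of finite type over $\dO_k$. If $\mathcal X(\dO_k)$ is empty, then
there is a single $X$-torsor under a finite $k$-group scheme that no point of
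$\prod_{v\nmid\infty}\mathcal X(\dO_v)$ survives.
\end{cor}

\dem The product is compact. Fix a torsor under a finite group scheme $G$. A class in
$\rH^1(k,G)$ that matches an integral adelic point is unramified outside a fixed
finite set. By Hermite's theorem there are finitely many such classes. Evaluation is
locally constant at each place, so the points that survive the torsor form a closed
set.

By (D), the intersection of these closed sets over all torsors is
$\mathcal X(\dO_k)=\emptyset$. So finitely many of them have empty intersection, and we
take the fibre product of the corresponding torsors.
\fin

\rems (1) The curves in Corollary~\ref{examples}~(d), and those of odd degree in (c),
have a single point at infinity. They carry no nonconstant unit, even over $\kbar$, and
the rank of their Jacobians is unrestricted. For once-punctured elliptic curves the
Brauer--Manin obstruction does not in general cut out the integral points, see
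\cite{hv}.

\smallskip

(2) A proof of the $p$-adic section conjecture for projective curves has been announced
in \cite{openai}. We have not used it. By the usual limit argument over neighbourhoods,
it implies that the localization of a section of $U$ at a finite place either comes
from a point or is cuspidal. Granting this, the Main Theorem takes the following form.
Over a totally real or CM field, a section $s$ of $U$ is rational if and only if it is
cuspidal at no finite place and $\kappa_s(x)$, $\kappa_s(1-x)$ lie in
$\dO_{k,S}^*\otimes\hat\bZ$ for some $S$.


\end{document}
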